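\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corr}[thm]{Corollary}
\newtheorem*{corr*}{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rmq}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\bA}{\mathbb A}
\newcommand{\EE}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\SL}{\operatorname{SL}}

\begin{document}
\title{The Lang--Lehmer Problem for Elliptic Curves in Positive Characteristic}
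\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small
\noindent\textbf{Summary:} We prove Lang's height conjecture for elliptic curves with separable $j$-invariant over function fields of characteristic $p$, with the best possible dependence on the field. The canonical height of a non-torsion point is at least $c(p)$ times the degree of the minimal discriminant, divided by the gonality of the field. We prove the corresponding bound for the regulator of any number of independent points, in which the gonality still occurs to the first power. As applications we count points of small height and bound the gonality of division covers.
}

\section{Introduction}\label{sec:intro}

\subsection{Overview}
Let $L$ be the function field of a smooth projective curve over an algebraically closed field $k$. Let $E/L$ be an elliptic curve with non-constant invariant $j_E$ and minimal discriminant divisor $\Delta_E$. The \emph{canonical height}
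\[
   \hat h_L(P)=\tfrac12\lim_{n\to\infty}n^{-2}\deg x(nP)
\]
is a quadratic form on $E(L)$ which is positive definite modulo torsion. Here $\deg$ is the degree of a function on the curve, so that $\hat h_L$ is multiplied by $[L':L]$ in a finite extension $L'/L$. We write $\Reg(P_1,\dots,P_r)$ for the Gram determinant of $P_1,\dots,P_r$ with respect to this form.

Two classical conjectures bound the height of a non-torsion point from below. Lang's conjecture \cite{lang} fixes the field and lets the elliptic curve vary. It predicts that $\hat h_L(P)\ge c(L)\deg\Delta_E$. The elliptic Lehmer conjecture fixes the elliptic curve and lets the field grow. In our normalization it predicts that $\hat h_L(P)\ge c(E)$. By the \emph{Lang--Lehmer problem} we mean their common refinement: if $L$ has degree $n$ over a rational function field, is
\begin{equation}\label{eqn:LL}
   \hat h_L(P)\ge \frac cn\,\deg\Delta_E
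\end{equation}
with $c>0$ independent of both $E$ and $L$? The least admissible $n$ is the \emph{gonality} $\gamma(L)$, the smallest degree of a non-constant element of $L$. Since
\[
   \gamma(L)\le\deg j_E\le\deg\Delta_E,
\]
the inequality \eqref{eqn:LL} contains both conjectures.

In this article we prove \eqref{eqn:LL} when $k$ has characteristic $p>0$ and $j_E$ is \emph{separable}, that is, not a $p$-th power in $L$. The constant depends only on $p$. Every elliptic curve over $L$ with non-constant invariant is isogenous to one with separable invariant, and \eqref{eqn:LL} is false without this hypothesis.

\subsection{Earlier Bounds}
Hindry and Silverman \cite{hs88} bounded $\hat h_L(P)/\deg\Delta_E$ from below in terms of the Szpiro ratio. Over function fields this gives Lang's conjecture, with a constant which decays exponentially in the genus of $L$. David \cite{david} and Petsche \cite{petsche}, working over number fields, made the dependence on the Szpiro ratio polynomial. Szpiro's inequality involves the genus, however, and the genus is unbounded already for fields of gonality two. In characteristic zero, bounds depending only on the gonality are due to Looper and Yap \cite{ly}, who treat abelian varieties of any dimension.

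For a fixed elliptic curve over a function field $L_0$, Hindry and Silverman \cite{hs90} proved that the normalized height $\hat h_L(P)/[L:L_0]$ is at least $c\,[L:L_0]^{-2}$, and Silverman \cite{sil24} gave an explicit constant. The conjectured exponent is $-1$. David and Hindry \cite{dh} formulated versions of Lehmer's problem for several points. For these one expects the same exponent $-1$ for the product of the normalized heights of $r$ independent points.

There is also a question of this kind with no points at all. Let $I(E/L)$ denote the index of the image of Galois in $\prod_{\ell\ne p}\SL_2(\Z_\ell)$, for the action on the torsion of $E$ of order prime to $p$. It is finite by Igusa \cite{igusa}. In characteristic zero the analogous index is $O(\gamma(L))$ by Abramovich \cite{abr}, and in characteristic $p$ Poonen \cite{poonen} bounded it in terms of $p$ and $\gamma(L)$. The index will appear as an extra factor in our lower bound.

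\subsection{The Method}
After a base change of bounded degree, $E$ is the pullback of one fixed curve $\EE$ over $K=k(u)$. Let $f\in L$ have degree $\gamma(L)$. As an algebraic function of $u$ it has height $\gamma(L)/[L:K]$. We adjoin $f$ as an extra coordinate to the points $P_1,\dots,P_r$. This turns \eqref{eqn:LL} into a Lehmer problem for a single point of $\EE^r\times\bP^1$, which must be solved without any logarithmic loss.

For this we use a congruence, following Dobrowolski \cite{dob} and Laurent \cite{laurent}. On a supersingular fiber of $\EE$, multiplication by a suitable power of $p$ is a Frobenius map. In particular Frobenius is central in the Galois group of the torsion field. This fact was used for lower bounds on heights by Habegger \cite{hab}, and it also underlies the gonality bounds in \cite{poonen}. Our comparison of the Hilbert functions of a point and of its images follows Amoroso and David \cite{ad} and, more closely, Amoroso and Viada \cite{av}.

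Those authors have many primes at their disposal. We have only one, so we use the iterates of a single inseparable map. This requires two further steps: a basis of polynomials whose height is bounded independently of the degree, and a proof that the iterates do not lower the degree of a geometrically reduced subvariety.

\subsection{Examples}\label{ssec:examples}
The following two constructions show what one can hope to prove. In both, $E_0/L_0$ is a fixed semistable curve with separable invariant, and $Q_1,\dots,Q_r\in E_0(L_0)$ are linearly independent.
\begin{enumerate}
\item Let $n,n_1,\dots,n_r$ be prime to $p$. Choose $P_j$ with $n_jP_j=Q_j$ and put $L=L_0(E_0[n],P_1,\dots,P_r)$ and $E=E_0\otimes L$. Then
\[
   \gamma(L)\le\gamma(L_0)\,[L:L_0]\le \gamma(L_0)\,I(E/L)\,n_1^2\cdots n_r^2 ,
\]
whereas $\Reg(P_1,\dots,P_r)/(\deg\Delta_E)^r$ is a fixed multiple of $(n_1\cdots n_r)^{-2}$. Hence
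\[
   \Reg(P_1,\dots,P_r)\le c'\,\frac{I(E/L)}{\gamma(L)}\,(\deg\Delta_E)^r
\]
with $c'$ independent of $n,n_1,\dots,n_r$.

\item Let $E=E_0^{(p^s)}$, let $P$ be a preimage of $Q_1$ under the Verschiebung $E\to E_0$, which has degree $p^s$, and put $L=L_0(P)$. Then $\gamma(L)\le p^s\gamma(L_0)$, while $\hat h_L(P)/\deg\Delta_E$ is a fixed multiple of $p^{-2s}$. So \eqref{eqn:LL} fails for inseparable invariants.
\end{enumerate}

\subsection{Results}
From now on $k$ is algebraically closed of characteristic $p>0$. The primes $2$ and $3$ are allowed.
\begin{enumerate}
\item Our main result says that the first example is extremal up to a constant.

\begin{thm*}[cf.\ Theorem~\ref{thm:main}]
For every $r\ge0$ there is a constant $c(p,r)>0$ with the following property. If $E/L$ has separable invariant and $P_1,\dots,P_r\in E(L)$ are linearly independent, then
\[
   \Reg(P_1,\dots,P_r)\ \ge\ c(p,r)\,\frac{I(E/L)}{\gamma(L)}\,(\deg\Delta_E)^r .
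\]
\end{thm*}

The case $r=1$ gives \eqref{eqn:LL}. By extension of the constant field, \eqref{eqn:LL} then holds for curves with separable invariant over every global field of degree $n$ over $\F_p(T)$.

\item The number of points of small height grows at most like the square root of the gonality, whatever the rank.

\begin{corr*}[cf.\ Corollary~\ref{corr:count}]
For $E/L$ as in the theorem and $B\ge1$, a subgroup of $E(L)$ of rank $r$ contains, modulo torsion, at most $c'(p,r)\,B^{r/2}\gamma(L)^{1/2}$ points of height at most $B\deg\Delta_E$.
\end{corr*}

\item Read as a bound for $\gamma(L)$, the theorem shows that the division covers in the first example have gonality comparable to their degree (Corollary~\ref{corr:division}).
\end{enumerate}

\begin{rmq}
Our constants are effective, but they tend to zero as $p$ grows. The theorem therefore does not imply \eqref{eqn:LL} in characteristic zero, and we make no claim there.
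\end{rmq}

\subsection{Structure}
In \S\ref{sec:curve} we fix the curve $\EE$ and construct the bases of bounded height. In \S\ref{sec:extra} we show that a point of small height and its iterates together impose few conditions on polynomials. The opposite estimate is prepared in \S\ref{sec:orbits}, on the iterates of a subvariety, and in \S\ref{sec:hilbert}, on Hilbert functions. We compare the two in \S\ref{sec:product} and deduce the results above in \S\ref{sec:appl}. Appendix~\ref{app} contains the interpolation statement used in \S\ref{sec:hilbert}.

\section{A Curve with a Supersingular Fiber}\label{sec:curve}

\subsection{The Frobenius Automorphism}
Let $\EE$ be the elliptic curve over $\F_p(u)$ with equation
\[
   y^2=x(x-1)(x-u)\quad\text{if }p\ne2,\qquad\qquad y^2+uxy+y=x^3\quad\text{if }p=2 .
\]
Its invariant is a separable rational function of $u$, of degree $6$ and $12$ respectively. Choose $b\in\overline{\F}_p$ such that the equation at $u=b$ defines a supersingular elliptic curve $\EE_b$. Some power of the Frobenius endomorphism of $\EE_b$ is a positive integer. We can therefore fix a power $m$ of $p$ such that, with $q=m^2$, we have $b\in\F_q$ and the $q$-Frobenius of $\EE_b$ is multiplication by $m$.

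Write $x(mP)=A(x(P))/B(x(P))$ with the usual multiplication polynomials $A,B\in\F_p[u][X]$. Here $A$ is monic of degree $q$ and $\deg B<q$. At $u=b$ the quotient is $X^q$, so that
\begin{equation}\label{eqn:lattes}
   A\equiv X^q,\qquad B\equiv1\pmod{u-b}.
\end{equation}

Put $K_0=\F_q(u)$ and $K=k(u)$, and let $K^s\subset\overline K$ be a separable and an algebraic closure of $K$. For $n$ prime to $p$ let $K_n=K(\EE[n])$, and let $\Omega\subset K^s$ be the union of these fields. They are unramified above $b$.

\begin{lemma}\label{lemma:sigma}
There is an automorphism $\sigma$ of $\Omega$ which is the identity on $K_0$, is the $q$-th power map on $k$, and preserves each $K_n$. It can be chosen so that for every place $v$ of $K_n$ above $b$ it preserves the valuation ring $\OO_v$, and
\[
   \sigma(a)\equiv a^q\pmod{u-b}\qquad\text{for all }a\in\OO_v .
\]
\end{lemma}
\begin{proof}
A place $v$ above $b$ embeds $K_n$ into $k(\!(u-b)\!)$. Raising coefficients to the $q$-th power is an automorphism of the latter field which fixes $K_0$ and satisfies the congruence. Reduction is injective on $\EE[n]$, so this automorphism acts on $\EE[n]$ as multiplication by $m$. Hence it restricts to an automorphism of $K_n$. The restriction is determined by its action on $K$ and on $\EE[n]$. It is therefore independent of $v$, and compatible with a change of $n$.
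\end{proof}

We extend $\sigma$ to $\overline K$ in any way. For $f\in\overline K$ and $P\in\EE(\overline K)$, both defined over a finite extension $L$ of $K$, set
\[
   h(f)=\frac{\deg f}{[L:K]},\qquad h(P)=\frac{2\hat h_L(P)}{[L:K]} .
\]
These \emph{normalized heights} do not depend on $L$ and are invariant under $\sigma$. They vanish only for $f\in k$ and for torsion points $P$.

\subsection{Local Heights}\label{ssec:local}
We recall the properties of N\'eron's local heights that we need; see \cite[Chap.~VI]{ataec}. For a valuation $v$ we write $\log|a|_v=-v(a)$ and $\log^+=\max(0,\log)$. Consider an elliptic curve given by a Weierstrass equation with discriminant $\Delta$. Its local height $\lambda_v$ does not depend on the equation and is compatible with extensions of the valued field. Summing over the places $w$ of $L$, normalized by $w(L^*)=\Z$, one has $\hat h_L(P)=\sum_w\lambda_w(P)$ for $P\neq O$. Moreover:
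\begin{enumerate}
\item[(L1)] The function $g_v(P)=2\lambda_v(P)-\frac16v(\Delta)$ differs from $\log^+|x(P)|_v$ by a bounded amount. The bound depends only on the valuations of the coefficients and of $\Delta$. The two functions agree if the equation is integral and $P$ reduces to a non-singular point.
\item[(L2)] If $P$, $T$ and $P\pm T$ are non-zero, then
\[
   \log|x(P)-x(T)|_v=g_v(P)+2\lambda_v(T)-\lambda_v(P+T)-\lambda_v(P-T).
\]
\item[(L3)] Put $n_v=\log^+|j|_v$. If $n_v=0$, let $\beta_v=0$. If $n_v>0$, let $\theta_v$ be the homomorphism to $\R/\Z$ given by Tate's uniformization and let $\beta_v=\frac12n_v\,\mathbf B_2\circ\theta_v$, where $\mathbf B_2$ is the periodic second Bernoulli function. Then $\lambda_v\ge\beta_v$, with equality at the non-zero torsion points of order prime to $p$.
\end{enumerate}
The function $\beta_v$ is even and takes values in $[-n_v/24,n_v/12]$. For $n$ prime to $p$, the distribution relation for $\mathbf B_2$ gives
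\begin{equation}\label{eqn:distribution}
   \sum_{nT=O}\beta_v(P+T)=\beta_v(nP).
\end{equation}

\subsection{Bases of Bounded Height}
We now return to $\EE$ and its given equation. Each place $v$ of $K$ is extended to $\overline K$ in an arbitrary way. We write $\partial^a$ for the Hasse derivative of order $a$, so that $G(X+Y)=\sum_a\partial^aG(X)Y^a$.

\begin{lemma}\label{lemma:basis}
There are numbers $c_v\ge0$, indexed by the places of $K$, with the following properties. Almost all $c_v$ vanish, $c_b=0$, and $c_0=\sum c_v$ depends only on $p$. For every $d\ge0$, the polynomials of degree at most $d$ over $\Omega$ have a basis which is permuted by $\sigma$, and each element $G$ of which is integral above $b$ and satisfies
\[
   \log|\partial^aG(x(P))|_v\le d\,g_v(P)+(a+1)c_v
\]
for all $v$, all $a\ge0$ and all non-torsion $P\in\EE(\overline K)$.
\end{lemma}
\begin{proof}
By (L1) we can choose $\kappa_v\ge n_v$ with $\bigl|g_v-\log^+|x|_v\bigr|\le\kappa_v$, and with $\kappa_v=0$ wherever the equation has good reduction. In particular $g_v\ge-\kappa_v$.

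For $n$ prime to $2p$, let $\chi_n\in K_0[X]$ be the monic polynomial of degree $(n^2-1)/2$ whose roots are the $x(T)$ with $O\ne T\in\EE[n]$. By the four-square theorem we can write
\[
   d+1=e+4p^2(l_1^2+l_2^2+l_3^2+l_4^2),\qquad 0\le e<4p^2,\quad l_i\ge0 .
\]
The polynomial
\[
   F=X^e\prod_{i=1}^4\chi_{2pl_i+1}\,\chi_{|2pl_i-1|}
\]
has degree $d+1$. Its roots lie in $\Omega$, are integral above $b$, and have multiplicity at most $\mu=4p^2+8$. Consider the polynomials $F/(X-\xi)^i$, where $\xi$ is a root and $i$ runs from $1$ to its multiplicity. By the partial fraction decomposition they form a basis of the polynomials of degree at most $d$. Since $\sigma$ fixes $F$, it permutes this basis.

Fix $v$ and $P$. To each linear factor $X-\xi$ of $F$ we attach a number $\tau$ such that
\[
   \log|x(P)-\xi|_v\le g_v(P)+\tau,\qquad|\tau|\le\kappa_v .
\]
For the factors of $X^e$ take $\tau=\kappa_v$. For the factor $X-x(T)$ of $\chi_n$, (L2) and (L3) allow us to take $\tau=2\beta_v(T)-\beta_v(P+T)-\beta_v(P-T)$. By \eqref{eqn:distribution}, the sum of these numbers over all factors of $\chi_n$ is $\beta_v(P)-\beta_v(nP)\le\kappa_v$. So the sum over all factors of $F$ is at most $\mu\kappa_v$.

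If $G=F/(X-\xi)^i$, then $\partial^aG$ is a sum of products obtained by omitting $i+a$ linear factors from $F$. Hence
\begin{align*}
   \log|\partial^aG(x(P))|_v&\le(d+1-i-a)\,g_v(P)+\mu\kappa_v+(i+a)\kappa_v\\
   &\le d\,g_v(P)+(3\mu+2a)\kappa_v .
\end{align*}
The lemma follows with $c_v=3\mu\kappa_v$.
\end{proof}

For a normalized place $w$ of a finite extension $L/K$, lying over $v$, we let $c_w$ be $c_v$ times the ramification index. The lemma then holds with $w$ in place of $v$, and $\sum_wc_w=[L:K]\,c_0$.

\section{Extrapolation}\label{sec:extra}

\subsection{Free Points and Their Orbits}\label{ssec:free}
\begin{dfn}
Let $P_1,\dots,P_r\in\EE(K^s)$ be linearly independent over $\Z$, and let $f\in K^s$ with $f\notin k$. We call each of the tuples
\[
   z=(x(P_1),\dots,x(P_r))\qquad\text{and}\qquad z=(x(P_1),\dots,x(P_r),f)
\]
a \emph{free point}, provided it is non-empty.
\end{dfn}
We denote the number of coordinates by $N$, so that $N=r$ or $N=r+1$. For $j\le r$ put $h_j=h(P_j)$ and $g_w(z_j)=g_w(P_j)$. For $j=r+1$ put $h_j=h(f)$ and $g_w(z_j)=\log^+|f|_w$. Then $h_j>0$, and $\sum_wg_w(z_j)=[L:K]\,h_j$ over any field of definition $L$.

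Let $\Pi=(\bP^1)^N$. Let $\phi:\Pi\to\Pi$ act by $A/B$ on the first $r$ coordinates and by $X\mapsto X^q$ on the remaining one, if there is one. Then $\phi(z)$ is again a free point, with heights $qh_j$. Since $\phi$ is defined over $K_0$, it commutes with $\sigma$. For a closed subset $Y\subset\Pi_\Omega$, let $\sigma(Y)$ be the subset defined by the conjugate equations, and put
\[
   \Psi(Y)=\sigma^{-1}(\phi(Y)).
\]
Let $Z$ be the closed point of $\Pi_\Omega$ defined by $z$, and let $Z_i=\Psi^i(Z)$. Thus a polynomial $s$ vanishes on $Z_i$ if and only if $s^{\sigma^i}(\phi^iz)=0$, where $\sigma^i$ acts on the coefficients.

Fix positive integers $d_1,\dots,d_N$ and put $\LL=\OO(d_1,\dots,d_N)$. Degrees of subvarieties of $\Pi$ are always taken with respect to $\LL$. We identify $\PP_t=H^0(\Pi,\LL^t)$ with the space of polynomials of degree at most $td_j$ in each $X_j$. For a closed subset $Y$, let $J_t(Y)\subset\PP_t$ consist of the sections vanishing on $Y$. The \emph{Hilbert function} $H(Y;t)$ is the codimension of $J_t(Y)$. Since $\phi^*\LL=\LL^q$, we have
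\begin{equation}\label{eqn:pullback}
   s\in J_t(\Psi Y)\iff\phi^*s^\sigma\in J_{qt}(Y).
\end{equation}

The aim of this section is the following estimate. It is essential that $c_1$ does not depend on $n$.

\begin{prop}\label{prop:extra}
There is a constant $c_1=c_1(p,N)$ such that
\[
   H(Z_1\cup\dots\cup Z_n;t)\le c_1H(Z;t)
\]
for every free point and all $n,t\ge1$ with $q^nt\sum_jd_jh_j\le1$.
\end{prop}

\subsection{Heights of Subspaces}
Let $K\subset K'\subset L$ be finite separable extensions, and let $\pi:C\to C'$ be the map of curves corresponding to $L/K'$. A subspace $M\subset(K')^e$ is the generic fiber of a saturated subsheaf $\MM\subset\OO_{C'}^e$. Its \emph{height} is
\[
   \hgt(M)=-\deg\MM/[K':K]\ \ge0 .
\]

\begin{lemma}\label{lemma:slope}
Let $\ell:M\to L$ be $K'$-linear. Let $e_w$ be real numbers, indexed by the places of $L$ and almost all zero, such that $\log|\ell(s)|_w\le e_w$ whenever $s\in M$ has $w$-integral coordinates. Then
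\[
   \hgt(\ker\ell)\le\hgt(M)+\rk(\ell)\,\frac{\sum_we_w}{[L:K]} .
\]
\end{lemma}
\begin{proof}
Let $\MM'$ be the sheaf attached to $\ker\ell$, and let $D=\sum\lfloor e_w\rfloor w$. By hypothesis, $\ell$ embeds $\mathcal Q=\MM/\MM'$ into $\pi_*\OO_C(D)$. Let $\tilde\pi:\widetilde C\to C'$ be a Galois closure of $\pi$, and let $\tau$ run through the maps $\widetilde C\to C$ over $C'$. Since $\pi$ is separable, $\tilde\pi^*\mathcal Q$ embeds into $\bigoplus_\tau\tau^*\OO_C(D)$. The projection to a suitable set of $\rk(\ell)$ summands is still injective. Taking determinants gives $\deg\mathcal Q\le\rk(\ell)\deg D/[L:K']$. Now use $\deg\MM'=\deg\MM-\deg\mathcal Q$.
\end{proof}

\subsection{The Congruence}
Let $K'$ be one of the fields $K_n$, and let $L/K'$ be a finite separable extension over which the points $P_j$ and the function $f$ are defined. The extension $L/K'$ may be ramified above $b$. We deal with this through the flatness of Frobenius, as in the comparison of symbolic and ordinary powers by Hochster and Huneke \cite{hh}.

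\begin{lemma}\label{lemma: congruence}
Let $Q$ be a power of $p$, and let $w$ be a place of $L$ above $b$. Let $s\in\PP_t$ have $w$-integral coefficients in $K'$, and assume that $\partial^\alpha s(z)=0$ for all $\alpha\in\{0,\dots,Q-1\}^N$. Then for every $i\ge1$,
\[
   \log|s^{\sigma^i}(\phi^iz)|_w\le\sum_jtd_j\,g_w((\phi^iz)_j)-Q\,w(u-b).
\]
\end{lemma}
\begin{proof}
The assumption says that $s$ lies in $\mathfrak m^{[Q]}$, the ideal generated by the $Q$-th powers of the elements of the maximal ideal $\mathfrak m$ of $z$ on $\Pi_{\overline K}$. This condition does not depend on coordinates.

Suppose first that all $z_j$ are $w$-integral. Let $v$ be the place of $K'$ below $w$, let $R=\OO_v[X_1,\dots,X_N]$, and let $\mathfrak p\subset R$ be the kernel of evaluation at $z$. Since $z$ is separable over $K'$, the ideal $\mathfrak p$ generates $\mathfrak m$. By faithful flatness, $s\in\mathfrak p^{[Q]}R_{\mathfrak p}$. So $as\in\mathfrak p^{[Q]}$ for some $a\in R$ outside $\mathfrak p$. The ring $R$ is regular, so its Frobenius is flat by Kunz \cite{kunz}, and
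\[
   s\in(\mathfrak p^{[Q]}:a^Q)=(\mathfrak p:a)^{[Q]}=\mathfrak p^{[Q]} .
\]
For $G\in\mathfrak p$, Lemma~\ref{lemma:sigma} and \eqref{eqn:lattes} give
\[
   G^{\sigma^i}(\phi^iz)\equiv G(z)^{q^i}=0\pmod{(u-b)\OO_w}.
\]
Hence $s^{\sigma^i}(\phi^iz)$ is divisible by $(u-b)^Q$, as required.

In general, for each $j$ with $|z_j|_w>1$ we use the coordinate $1/X_j$ and divide $s$ by $X_j^{td_j}$. By \eqref{eqn:lattes}, in the new coordinate $\phi$ is again congruent to the $q$-th power map, so the same argument applies. The factors by which we divided account for the sum in the statement, because $g_w=\log^+|\cdot|_w$ at places above $b$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:extra}}
Give $\PP_t$ the basis obtained by multiplying the bases of Lemma~\ref{lemma:basis} in the first $r$ variables with the monomials in the remaining one. Among the torsion fields choose $K'$ so large that this basis is defined over $K'$ and $[K'(z):K']=[\Omega(z):\Omega]$. We now regard $\PP_t$ as a vector space over $K'$. Evaluation at $z$ has rank $H=H(Z;t)$ on it. We measure heights of subspaces in the chosen basis. As $\sigma$ permutes the basis, it preserves these heights.

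Let $L$ be as in the previous subsection. If $s\in\PP_t$ has $w$-integral coordinates, then by Lemma~\ref{lemma:basis}
\begin{equation}\label{eqn:size}
   \log|\partial^\alpha s(\phi^iz)|_w\le\sum_jtd_j\,g_w((\phi^iz)_j)+(|\alpha|+N)\,c_w .
\end{equation}
For $i\le n$, the sum of the right hand side over all $w$, divided by $[L:K]$, is at most $1+(|\alpha|+N)c_0$.

Let $Q$ be the least power of $p$ with $Q\ge Nc_0+2$. Let $M_0\subset\PP_t$ be the common kernel of the maps $s\mapsto\partial^\alpha s(z)$ for $\alpha\in\{0,\dots,Q-1\}^N$. Each of these maps has rank at most $H$, because $\partial^\alpha$ preserves $\PP_t$. Imposing them one at a time and using Lemma~\ref{lemma:slope}, we obtain
\begin{equation}\label{eqn:M0}
   \operatorname{codim}M_0\le Q^NH,\qquad\hgt(M_0)\le Q^NH\,(1+NQc_0).
\end{equation}

For $1\le i\le n$, let $M_i$ consist of the elements of $M_{i-1}$ which vanish on $Z_i$. Then $\sigma^iM_i$ is the kernel of evaluation at $\phi^iz$ on $\sigma^iM_{i-1}$. We apply Lemma~\ref{lemma:slope} to this map. Away from $b$ we use \eqref{eqn:size} with $\alpha=0$. Above $b$ we use Lemma~\ref{lemma: congruence}, which applies because our basis is integral there and $\sigma$ preserves the valuation rings. Since $\sum_{w\mid b}w(u-b)=[L:K]$, we get
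\begin{align*}
   \hgt(M_i)&\le\hgt(M_{i-1})+(1+Nc_0-Q)\dim(M_{i-1}/M_i)\\
   &\le\hgt(M_{i-1})-\dim(M_{i-1}/M_i).
\end{align*}
Heights are non-negative, so $\dim(M_0/M_n)\le\hgt(M_0)$. Together with \eqref{eqn:M0} this gives
\[
   H(Z_1\cup\dots\cup Z_n;t)\le\operatorname{codim}M_n\le Q^N(2+NQc_0)\,H .
\]
This proves the proposition. \qed

\section{Orbits of Subvarieties}\label{sec:orbits}

Throughout this section $z$ is a free point, and $W\subset\Pi_\Omega$ is an integral closed subvariety of dimension $\nu$ containing $Z$.

Let $\widetilde\Pi=\EE^r$ if $N=r$, and $\widetilde\Pi=\EE^r\times\bP^1$ if $N=r+1$. Let $\varpi:\widetilde\Pi\to\Pi$ be the quotient by $\{\pm1\}^r$. On $\widetilde\Pi$ we take degrees with respect to $\varpi^*\LL$. Let $\psi:\widetilde\Pi\to\widetilde\Pi$ be multiplication by $p$ on $\EE^r$ and $X\mapsto X^{p^2}$ on $\bP^1$. It pulls $\varpi^*\LL$ back to its $p^2$-th power. If $m=p^e$, then $\varpi\circ\psi^e=\phi\circ\varpi$.

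Since its invariant is transcendental, $\EE$ is ordinary and has endomorphism ring $\Z$ over $\overline K$. So multiplication by $p$ is the relative Frobenius followed by an \'etale isogeny.

\subsection{Degrees Do Not Drop}
We first recall a consequence of the separability of $j_\EE$. Let $T_0\in\EE(\overline K)$ have order $p$. If $T_0$ were defined over $K^s$, then $\EE$ would be the Frobenius twist of $\EE/\langle T_0\rangle$ over $K^s$, and $j_\EE$ would be a $p$-th power. Hence $T_0$ is not defined over $K^s$. The connected component of the scheme $\EE[p]_{K^s}$ through $T_0$ has length $p$, so it must be the spectrum of a field. Therefore:
\begin{equation}\label{eqn:igusa}
   \parbox{.84\textwidth}{\emph{A closed subscheme of $\EE[p]$ which is defined over $K^s$ and contains $T_0$ contains, over $\overline K$, every tangent vector to $\EE$ at $T_0$.}}
\end{equation}

\begin{prop}\label{prop:degree}
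If $W$ is geometrically reduced, then $\deg\Psi^i(W)\ge\deg W$ for all $i\ge0$.
\end{prop}
\begin{proof}
Let $\widetilde W=\varpi^{-1}(W)$, with its reduced structure. The map $\varpi$ is \'etale at points whose elliptic coordinates are non-torsion. So $\widetilde W$ is geometrically reduced of degree $2^r\deg W$, and $\psi^{ei}(\widetilde W)=\varpi^{-1}(\phi^iW)$ has degree $2^r\deg\Psi^i(W)$. Images of geometrically reduced varieties are geometrically reduced. It therefore suffices to prove that $\deg\psi(Y)\ge\deg Y$ for every geometrically reduced $Y\subset\widetilde\Pi_{K^s}$ of pure dimension $\nu$. By the projection formula, this holds if $Y\to\psi(Y)$ has degree at most $p^{2\nu}$ over each component of $\psi(Y)$.

Let $V$ be a component of $Y$, and let $\rho$ be the generic rank of the differential of the projection $V\to\EE^r$. The components of $Y$ with image $\psi(V)$ are translates of $V$ by $p$-torsion points. So the degree in question is the product of the inseparable degree of $\psi|_V$ and the number of points in a general fiber. We bound these two factors.

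Let $\mathcal F$ be the function field of $V$ over $\overline K$, and let $\mathcal F_1$ be that of its image in $\EE^r$. Then $\mathcal F=\mathcal F_1(X)$, where $X$ is the coordinate on $\bP^1$; we take $X=0$ if this coordinate is absent or constant on $V$. The inseparable degree of $\psi|_V$ is
\[
   [\mathcal F:\mathcal F_1^p(X^{p^2})]=[\mathcal F:\mathcal F^p]\,[\mathcal F:\mathcal F_1(X^p)]=p^\nu\,[\mathcal F:\mathcal F_1\mathcal F^p]=p^{2\nu-\rho},
\]
because the module of differentials of $\mathcal F/\mathcal F_1$ has dimension $\nu-\rho$.

Next let $y$ be a general point of $V(K^s)$. The points of $Y$ in its fiber have the form $y+\mathbf nT_0$ with $\mathbf n\in\F_p^r$. As $y$ is general, for each $\mathbf n$ which occurs the translate $V+\mathbf nT_0$ is a component of $Y$, and $Y$ is smooth at $y+\mathbf nT_0$. The morphism $\EE[p]\to\widetilde\Pi$ given by $T\mapsto y+\mathbf nT$ is defined over $K^s$. Apply \eqref{eqn:igusa} to the inverse image of $Y$. If $\xi$ spans the Lie algebra of $\EE$, we find that the invariant vector field $(n_1\xi,\dots,n_r\xi)$ is tangent to $V+\mathbf nT_0$ at $y+\mathbf nT_0$. By translation it is tangent to $V$ at $y$. Hence all the vectors $\mathbf n$ which occur lie in a subspace of $\overline K{}^r$ of dimension $\rho$. Such a subspace contains at most $p^\rho$ elements of $\F_p^r$.

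The product of the two factors is thus at most $p^{2\nu}$.
\end{proof}

\subsection{No Repetitions}
\begin{prop}\label{prop:distinct}
If $W\ne\Pi$, then the varieties $\Psi^i(W)$, $i\ge0$, are pairwise distinct.
\end{prop}
\begin{proof}
Suppose that $\Psi^i(W)=\Psi^{i+n}(W)$ with $n\ge1$. Replacing $z$ and $W$ by their images under $\phi^i$, we may assume that $\phi^n(W)=\sigma^n(W)$. Then $\sigma^{-n}\psi^{en}$ permutes the components of $\varpi^{-1}(W)$ over $\overline K$. Put $P=(P_1,\dots,P_r)$, and let $V$ be a component containing $P$, respectively $(P,f)$. After replacing $n$ by a multiple we have
\begin{equation}\label{eqn:periodic}
   \vartheta^l(V)=\sigma^{nl}(V)\quad\text{for all }l\ge1,\qquad\text{where }\vartheta=\psi^{en}.
\end{equation}
Here $\vartheta$ is multiplication by $M=m^n$ on $\EE^r$, and $X\mapsto X^{M^2}$ on $\bP^1$. If the projection $V\to\EE^r$ is not generically finite, then $V=V_0\times\bP^1$, where $V_0\ne\EE^r$ contains $P$ and satisfies \eqref{eqn:periodic}. In that case we discard the last coordinate. So we may assume that the projection has finite degree $a$ onto its image.

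Conjugation preserves degrees, so by \eqref{eqn:periodic} the map $\vartheta^l|_V$ has degree $M^{2l\nu}$. On a $\nu$-dimensional subvariety of $\EE^r$, multiplication by $M^l$ has inseparable degree $M^{l\nu}$. Hence the inseparable degree of $\vartheta^l|_V$ is at most $aM^{l\nu}$, and its separable degree is at least $M^{l\nu}/a$.

Let $S\subset\EE^r$ be the reduced stabilizer of $V$ under translation. The separable degree of $\vartheta^l|_V$ equals the number of geometric $M^l$-torsion points of $S$, which is $O(M^{l\dim S})$. Letting $l$ grow we get $\dim S\ge\nu$. So $V$ is a single orbit of the identity component $S^0$.

If the factor $\bP^1$ is present, then $V$ projects to the point $f$, and \eqref{eqn:periodic} gives $f^{M^2}=\sigma^n(f)$. Thus $h(f)=0$, a contradiction. Otherwise $S^0\ne\EE^r$, and $S^0$ lies in the kernel of a non-zero homomorphism $\EE^r\to\EE$, given by integers $a_1,\dots,a_r$. This homomorphism maps $V$ to the point $P'=\sum a_jP_j$, and \eqref{eqn:periodic} gives $MP'=\sigma^n(P')$. Thus $h(P')=0$ and $P'$ is torsion, which contradicts the independence of the $P_j$.
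\end{proof}

\section{Hilbert Functions}\label{sec:hilbert}

In this section $\Pi$, $\LL$ and $\PP_t$ are considered over an arbitrary infinite field $F$. The first estimate below is due to Chardin \cite{chardin}. The second is a variant of the lower bound of Chardin and Philippon \cite{cp}. We give the proofs because we need constants which are independent of $d_1,\dots,d_N$, and because $F$ may be imperfect.

\begin{lemma}\label{lemma:upper}
If $F$ is algebraically closed and $Y\subset\Pi$ is reduced of pure dimension $\nu$, then $H(Y;t)\le\binom{t+\nu}\nu\deg Y$.
\end{lemma}
\begin{proof}
We may assume that $Y$ is irreducible. As $\LL$ is very ample, $\nu+1$ general elements of $\PP_1$ define a finite separable map $Y\to\bP^\nu$ of degree $\deg Y$. Choose a point over which it is \'etale. Suppose that $s\in\PP_t$ vanishes on $Y$ to order at least $t+1$ at each point of the fiber. Its norm is a form of degree $t\deg Y$ with a zero of order at least $(t+1)\deg Y$. So the norm is zero, and $s$ vanishes on $Y$. Our supposition amounts to at most $\binom{t+\nu}\nu\deg Y$ linear conditions.
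\end{proof}

\begin{lemma}\label{lemma:lower}
Let $W_1,\dots,W_n\subset\Pi$ be distinct integral closed subvarieties of dimension $\nu$ which meet $\bA^N$. Suppose that each $W_i$ is an irreducible component of the zero set of some subset of $\PP_\delta$. Then for $t\ge\rho\ge n(N\delta+1)$,
\[
   H(W_1\cup\dots\cup W_n;t)\ge\binom{t-\rho+\nu}\nu\sum_i\deg W_i .
\]
\end{lemma}
\begin{proof}
Choose $s_0,\dots,s_\nu\in\PP_1$ without common zero on $\bigcup W_i$. They define finite surjections $W_i\to\bP^\nu$ of degree $\deg W_i$. Through $T_l\mapsto s_l/s_0$, the function field $F(W_i)$ becomes an extension of degree $\deg W_i$ of $F'=F(T_1,\dots,T_\nu)$. It is generated by the coordinates $X_j$, so it is the residue field of a closed point $w_i\in\bA^N_{F'}$. These points are distinct. Each $w_i$ is an isolated common zero of the given equations for $W_i$ and the polynomials $s_l-T_ls_0$.

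Write $\PP'_t=\PP_t\otimes F'$ and $\rho_0=N\delta$. By Proposition~\ref{prop:interp}, $\PP'_{\rho_0}$ maps onto $F(W_i)$. It follows that the ideal of $w_i$ is generated by its elements in $\PP'_{\rho_0+1}$. Indeed, modulo the ideal generated by those elements we have $\PP'_{\rho_0+1}\subset\PP'_{\rho_0}$, and so by induction every polynomial is congruent to an element of $\PP'_{\rho_0}$.

Hence for $i'\ne i$ some element of $\PP'_{\rho_0+1}$ vanishes at $w_{i'}$ but not at $w_i$. Multiplying $\PP'_{\rho_0}$ by products of $n-1$ such elements, we see that $\PP'_\rho$ maps onto $\prod_iF(W_i)$. So $\PP_\rho$ contains $\sum_i\deg W_i$ elements whose images are linearly independent over $F'$. Their products with the monomials of degree $t-\rho$ in $s_0,\dots,s_\nu$ lie in $\PP_t$, and their restrictions to $\bigcup W_i$ are linearly independent over $F$.
\end{proof}

\section{The Product Inequality}\label{sec:product}

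We can now solve the Lehmer problem for free points. The degree which enters is the degree over the whole torsion field $\Omega$.

\begin{thm}\label{thm:product}
There is a constant $\epsilon=\epsilon(p,N)>0$ such that every free point $z$ with $N$ coordinates satisfies
\[
   [\Omega(z):\Omega]\;h_1\cdots h_N\ge\epsilon^N .
\]
\end{thm}
\begin{proof}
With $c_1$ from Proposition~\ref{prop:extra}, set
\[
   n=\lceil2c_1\rceil,\qquad R=2N(N+1)\,n\,q^{2n},\qquad\epsilon_N=\frac1{N(Rq^n)^N},
\]
and let $\epsilon=\min(\epsilon_1,\dots,\epsilon_N)$. Put $d_j=\lfloor\epsilon/h_j\rfloor$. Since $d_j+1>\epsilon/h_j$, it is enough to prove that
\begin{equation}\label{eqn:goal}
   [\Omega(z):\Omega]\ge\prod_j(d_j+1).
\end{equation}
This is clear if all $d_j$ vanish. Otherwise we delete the coordinates with $d_j=0$. This leaves a free point, does not increase the left hand side, and does not change the right hand side. We let $N$, $c_1$, $n$ and $R$ refer to the new number of coordinates. Then $d_j\ge1$ and $d_jh_j\le\epsilon_N$ for all $j$, and we use the notation of \S\ref{ssec:free}. Suppose that \eqref{eqn:goal} fails.

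\medskip\noindent\textbf{A stable dimension.}
For $i\ge0$ and $t\ge1$, let $Y_{i,t}\subset\Pi_\Omega$ be the zero set of $J_t(Z_i)$, and let $\nu(i,t)$ be its dimension at the point $Z_i$. We have $\deg Z_i\le[\Omega(z):\Omega]<\dim\PP_1$, so $J_1(Z_i)\ne0$. As $\LL$ is generated by its sections, $Y_{i,t+1}\subset Y_{i,t}$. By \eqref{eqn:pullback}, $\Psi(Y_{i,qt})\subset Y_{i+1,t}$. Since $\phi$ is finite, it follows that
\begin{equation}\label{eqn:monotone}
   \nu(i,t+1)\le\nu(i,t)\le N-1,\qquad\nu(i,qt)\le\nu(i+1,t).
\end{equation}
Hence the $N+1$ numbers $\nu(ln,R^{N-l})$, $0\le l\le N$, form a non-decreasing sequence in $\{0,\dots,N-1\}$. Two consecutive terms, say those for $l$ and $l+1$, have the same value $\nu$.

Put $\delta_0=R^{N-l-1}$ and replace $z$ by $\phi^{ln}z$, keeping the same $d_j$. This replaces each $Z_i$ by a conjugate of $Z_{i+ln}$. We now have
\begin{equation}\label{eqn:stable}
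   \nu(0,R\delta_0)=\nu(n,\delta_0)=\nu<N,\qquad R\delta_0\sum_jd_jh_j\le R^Nq^{Nn}N\epsilon_N=1 .
\end{equation}
Define
\[
   \delta=q^n\delta_0,\qquad\rho=n(N\delta+1),\qquad t=2N\rho .
\]
Then $q^nt\le R\delta_0$ by the choice of $R$. Moreover $(1-\frac1{2N})^\nu>\frac12$, so
\begin{equation}\label{eqn:binomial}
   \binom{t-\rho+\nu}\nu>\frac12\binom{t+\nu}\nu .
\end{equation}

\medskip\noindent\textbf{The varieties $W_i$.}
Let $W$ be a $\nu$-dimensional irreducible component of $Y_{0,R\delta_0}$ through $Z$. For $0\le i\le n$ put $W_i=\Psi^i(W)$. Since $q^it\le R\delta_0$, we have
\[
   Z_i\subset W_i\subset Y_{i,t}\subset Y_{i,\delta}.
\]
The first two inclusions show that
\begin{equation}\label{eqn:same}
   J_t(W_i)=J_t(Z_i).
\end{equation}
By \eqref{eqn:monotone} and \eqref{eqn:stable}, $\nu(i,\delta)\le\nu(i,q^{n-i}\delta_0)\le\nu(n,\delta_0)=\nu$. So $W_i$ is an irreducible component of $Y_{i,\delta}$, and Lemma~\ref{lemma:lower} applies to it.

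\medskip\noindent\textbf{The variety $W$ is geometrically reduced.}
Let $W'$ be the reduced scheme underlying $W_{\overline K}$. The components of $W_{\overline K}$ are conjugate, so they have a common multiplicity $\mu$, and $\deg W=\mu\deg W'$. Because $z$ is separable, $Z_{\overline K}$ is reduced and hence is a subscheme of $W'$. By \eqref{eqn:binomial}, \eqref{eqn:same} and Lemmas~\ref{lemma:upper} and~\ref{lemma:lower},
\[
   \frac12\binom{t+\nu}\nu\deg W<H(W;t)=H(Z;t)\le H(W';t)\le\binom{t+\nu}\nu\deg W' .
\]
Thus $\mu=1$. As $W$ is integral, it is geometrically reduced. We have also shown that $H(Z;t)\le\binom{t+\nu}\nu\deg W$.

\medskip\noindent\textbf{The contradiction.}
By Propositions~\ref{prop:degree} and~\ref{prop:distinct}, the varieties $W_1,\dots,W_n$ are distinct and have degree at least $\deg W$. Proposition~\ref{prop:extra} applies by \eqref{eqn:stable}. Combining it with Lemma~\ref{lemma:lower}, \eqref{eqn:binomial} and \eqref{eqn:same}, we find
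\begin{align*}
   \frac n2\binom{t+\nu}\nu\deg W&<H(W_1\cup\dots\cup W_n;t)=H(Z_1\cup\dots\cup Z_n;t)\\
   &\le c_1H(Z;t)\le c_1\binom{t+\nu}\nu\deg W .
\end{align*}
This contradicts $n\ge2c_1$.
\end{proof}

\section{Regulators and Gonality}\label{sec:appl}

\subsection{The Lower Bound}
\begin{thm}\label{thm:main}
For every prime $p$ and every $r\ge0$ there is a constant $c(p,r)>0$ with the following property. Let $L$ be the function field of a curve over an algebraically closed field of characteristic $p$. Let $E/L$ be an elliptic curve with $j_E\notin L^p$, and let $P_1,\dots,P_r\in E(L)$ be linearly independent over $\Z$. Then
\[
   \hat h_L(P_1)\cdots\hat h_L(P_r)\ \ge\ \Reg(P_1,\dots,P_r)\ \ge\ c(p,r)\,\frac{I(E/L)}{\gamma(L)}\,(\deg\Delta_E)^r .
\]
\end{thm}
\begin{proof}
The first inequality is Hadamard's. By Minkowski's second theorem, the lattice spanned by the $P_j$ contains $r$ independent points the product of whose heights is at most a constant, depending on $r$, times $\Reg(P_1,\dots,P_r)$. So it suffices to prove the lower bound for products of heights.

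We first do this with $\deg j_E$ in place of $\deg\Delta_E$. Let $j_0\in\{6,12\}$ be the degree of $j_\EE$. Adjoin to $L$ a solution $u$ of $j_\EE(u)=j_E$, and then make a separable extension of degree at most two over which $E$ becomes isomorphic to $\EE$. We obtain a separable extension $L'/L$ of degree at most $24$ which contains $K=k(u)$. Since $j_E\notin L^p$, the extension $L/k(j_E)$ is separable, and hence so is $L'/K$. We embed $L'$ into $K^s$.

Let $f\in L$ have degree $\gamma(L)$. Then $z=(x(P_1),\dots,x(P_r),f)$ is a free point. From $j_0\,[L':K]=[L':L]\deg j_E$ we get
\[
   h_j=\frac{2j_0\,\hat h_L(P_j)}{\deg j_E}\quad(j\le r),\qquad\qquad h_{r+1}=\frac{[L':L]\,\gamma(L)}{[L':K]} .
\]
Put $K'=L'\cap\Omega$. As $\Omega/K$ is Galois, $[\Omega(z):\Omega]\le[L':K']$. Theorem~\ref{thm:product} therefore gives
\[
   \frac{24\,\gamma(L)}{[K':K]}\ \prod_{j=1}^r\frac{24\,\hat h_L(P_j)}{\deg j_E}\ \ge\ \epsilon^{r+1}.
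\]
The image of Galois for $\EE$ over $L'$ is $\operatorname{Gal}(\Omega/K')$. Hence
\[
   I(E/L)\le I(\EE/L')=[K':K]\,I(\EE/K).
\]
The index $I(\EE/K)$ is finite by Igusa's theorem \cite{igusa}. It does not change under extension of the algebraically closed constant field, so it depends only on $p$. This proves that
\begin{equation}\label{eqn:withj}
   \hat h_L(P_1)\cdots\hat h_L(P_r)\ge c_2(p,r)\,\frac{I(E/L)}{\gamma(L)}\,(\deg j_E)^r
\end{equation}
for some $c_2(p,r)>0$.

If $\deg\Delta_E\le2\deg j_E$, we are done. Otherwise we use a standard argument with the additive fibers. Let $P\in E(L)$ be non-torsion. At an additive place $w$ the component group has order at most $4$. So $12P$ reduces to a non-singular point of a minimal equation, and $\lambda_w(12P)\ge\frac1{12}w(\Delta_E)$ by (L1). At the remaining places $\lambda_w(12P)\ge-\frac1{24}w(\Delta_E)$ by (L3), and these places contribute at most $\deg j_E$ to $\deg\Delta_E$. Therefore
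\[
   144\,\hat h_L(P)\ge\tfrac1{12}(\deg\Delta_E-\deg j_E)-\tfrac1{24}\deg j_E\ge\tfrac1{48}\deg\Delta_E .
\]
By \eqref{eqn:withj} with $r=0$, the ratio $I(E/L)/\gamma(L)$ is bounded in terms of $p$. So the theorem holds in this case as well.
\end{proof}

\subsection{Counting Points of Small Height}
\begin{corr}\label{corr:count}
Let $E/L$ be as in Theorem~\ref{thm:main}, let $\Lambda\subset E(L)/E(L)_{\rm tors}$ be a subgroup of rank $r$, and let $B\ge1$. Then
\[
   \#\{P\in\Lambda\mid\hat h_L(P)\le B\deg\Delta_E\}\le c'(p,r)\,B^{r/2}\left(\frac{\gamma(L)}{I(E/L)}\right)^{1/2}.
\]
\end{corr}
\begin{proof}
Let $P_1,\dots,P_r$ realize the successive minima of $\Lambda$. By the usual bound for the number of lattice points in terms of successive minima \cite{henk}, the left hand side is at most a constant depending on $r$ times
\[
   B^{r/2}\prod_{j=1}^r\max\left(1,\frac{\deg\Delta_E}{\hat h_L(P_j)}\right)^{1/2}.
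\]
Apply Theorem~\ref{thm:main} to those $P_j$ for which $\hat h_L(P_j)<\deg\Delta_E$.
\end{proof}

\subsection{Another Application: Division Covers}
\begin{corr}\label{corr:division}
Let $E/L_0$ have separable invariant, and let $Q_1,\dots,Q_r\in E(L_0)$ be linearly independent. There is a constant $c>0$ with the following property. If $L/L_0$ is a finite separable extension and each $Q_j$ is divisible by $n_j$ in $E(L)$, then
\[
   \gamma(L)\ge c\,I(E/L)\,n_1^2\cdots n_r^2 .
\]
\end{corr}
\begin{proof}
Write $Q_j=n_jP_j$. The regulator of the $P_j$ over $L$ equals $[L:L_0]^r\prod_jn_j^{-2}$ times the regulator of the $Q_j$ over $L_0$. The minimal discriminant of $E$ over $L$ has degree at least $[L:L_0]$, since the invariant does. Now apply Theorem~\ref{thm:main}.
\end{proof}

In particular, for the fields of \S\ref{ssec:examples}, Example~1, the ratio $\gamma(L)/[L:L_0]$ stays between two positive constants.

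\appendix
\section{Interpolation at an Isolated Zero}\label{app}

We prove here the statement used in Lemma~\ref{lemma:lower}, by the classical argument with the B\'ezoutian. It rests on the following result of Wiebe (see \cite[\S2.3]{bh}). Let $x_1,\dots,x_N$ be a regular system of parameters of a regular local ring, and let $f_i=\sum_jb_{ij}x_j$, $1\le i\le N$, be a system of parameters. Then $\det(b_{ij})$ does not lie in the ideal $(f_1,\dots,f_N)$.

\begin{prop}\label{prop:interp}
Let $F$ be an infinite field. Let $w\in\bA^N_F$ be a closed point which is isolated in the zero set of a subset of $\PP_\delta$. Then $\PP_{N\delta}$ maps onto the residue field of $w$.
\end{prop}
\begin{proof}
Since $F$ is infinite, the linear span of the given subset contains a system of parameters $f_1,\dots,f_N$ of the local ring of $\bA^N_F$ at $w$. Let $R$ be the local ring of $F[X]/(f_1,\dots,f_N)$ at $w$. We show that $\PP_{N\delta}\to R$ is surjective. For this we may extend scalars to the algebraic closure of $F$. Then $R$ becomes the product of the local rings $R_y$ at finitely many isolated common zeros $y$ of the $f_i$.

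Changing one variable at a time, write
\[
   f_i(X)-f_i(Y)=\sum_jb_{ij}(X,Y)(X_j-Y_j),
\]
where each $b_{ij}$ has degree at most $\delta d_l$ in each $X_l$. Let $\Theta=\det(b_{ij})$. As a polynomial in $X$ it belongs to $\PP_{N\delta}$. Regard $\Theta$ as an element of $R\otimes R$, and define
\[
   \iota:R^*\to R,\qquad\iota(\ell)=(1\otimes\ell)(\Theta),
\]
where $R^*$ is the dual vector space. The image of $\iota$ lies in the image of $\PP_{N\delta}$.

By Cramer's rule, $(X_j-Y_j)\,\Theta=0$ in $R\otimes R$ for every $j$. So $\iota$ is $R$-linear. The simple submodules of $R^*$ are spanned by the evaluations at the points $y$. The evaluation at $y$ is mapped to $\Theta(X,y)$, which is non-zero in $R_y$ by Wiebe's result. Hence $\iota$ is injective. Since $\dim R^*=\dim R$, it is surjective.
\end{proof}

\end{document}
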